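\documentclass[aps,prd,11pt,notitlepage]{revtex4}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title{The equation of state of a vortex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The geometric volume of a soliton is known to act as its thermodynamical volume, provided that the problem at fixed volume has solutions. Whether these exist and describe the ground state has been left open. We settle this for abelian Higgs vortices of any vortex number $N$, at every area for couplings $\lambda\le 1$ and at areas up to $4\pi N/\lambda$ for $\lambda>1$. Among configurations of arbitrary shape there is exactly one ground state, a round $N$-vortex which fills a disc. Its energy is strictly convex in the area and obeys $P=-dE/dV$, and we find the exact asymptotics of the equation of state. The same method proves that for $\lambda<1$ the round $N$-vortex is the unique global energy minimum in the whole plane, for every $N$.
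\end{abstract}
\maketitle

\section{Introduction}

Topological solitons behave in many respects like lumps of matter \cite{MS}, so one may ask how much room they take and how they resist compression. Adam, Haberichter and Wereszczynski \cite{AHW} proposed to measure a soliton by its geometric volume $V$, the volume of the region where it differs from the vacuum. For scalar theories with isolated vacua they showed that the Lagrange multiplier which fixes $V$ equals the spatial average $P$ of the pressure density. This identifies $V$ with the volume in
\be \label{thermo}
P=-\frac{dE}{dV}.
\ee
Adam, Speight and Wereszczynski \cite{ASW} extended the argument to gauge theories. They also suggested that a round vortex which reaches the vacuum on the boundary of a disc should be regarded as a squeezed vortex.

In more than one space dimension these general results are conditional. They apply to a solution of the constrained problem, if there is one. They do not show that the lowest energy at fixed $V$ is attained, that it is differentiable in $V$, or that it defines a single pressure. Indeed, competing branches and first-order transitions are left as possibilities in \cite{AHW}, as is the fate under pressure of a family of solutions which are degenerate at $P=0$. The difficulty is that the region occupied by the soliton is itself unknown, and may have any shape and any number of components.

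Here we remove these conditions for the abelian Higgs model in the plane, with coupling $\lambda$ (critical at $\lambda=1$) and vortex number $N\ge1$. ``Volume'' then means area. Whenever
\be \label{range}
\lambda\le 1 \qquad \mbox{or} \qquad \lambda V\le 4\pi N ,
\ee
we prove that the squeezed round vortex is the only ground state at finite volume $V$, that (\ref{thermo}) holds for the ground state energy, and that $PV$ decreases strictly with $V$. We obtain the behaviour of $P(V)$ at high pressure and, for $\lambda\le1$, at low pressure.

The limit $V=\infty$ is of independent interest. Round vortices in the plane exist \cite{BC} and are unique among round solutions \cite{Mu1}. For $N\ge2$ they are linearly stable if $\lambda<1$ and unstable if $\lambda>1$ \cite{GS}, as conjectured in \cite{JT}. Away from $\lambda=1$, global minimality has been proved for $N=1$, by Rivi\`ere for large $\lambda$ \cite{Ri} and very recently by Murakami for all $\lambda$ \cite{Mu2}. We prove it for all $N$ when $\lambda<1$. To our knowledge the case $N\ge2$ was open.

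Our proof rearranges the modulus of the Higgs field, as does \cite{Mu2}. The use of level sets together with the flux or winding which they enclose goes back to Erd\H{o}s \cite{Er} and Sandier \cite{Sa}. The new step is to bound the energy by a relaxed radial functional, which is in general smaller than the radial energy, and then to show that the two agree at the minimum. We treat round configurations first and general ones afterwards.

\section{A rotationally symmetric example}

The static energy is $E=\int d^2x\,\mathcal{E}$, with
\be
\mathcal{E}=\frac12B^2+\frac12|D\phi|^2+U(|\phi|),\qquad U(t)=\frac{\lambda}{8}(1-t^2)^2,\qquad \lambda>0,
\ee
where $D=\nabla-iA$ and $B=\curl A$. The stress tensor and the pressure density are
\be
T_{ij}={\rm Re}\,(\overline{D_i\phi}D_j\phi)+\delta_{ij}(B^2-\mathcal{E}),\qquad
\mathcal{P}=\frac12\sum_iT_{ii}=\frac12B^2-U .
\ee
In particular, the model is not a perfect fluid. A round configuration has the form
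\be
\phi=f(r)e^{iN\theta},\qquad A=(N-a(r))\,d\theta .
\ee
Then $B=-a'/r$ and $|D\phi|^2=f'^2+q^2$, where $q\equiv fa/r$. The field equations are the case $\sigma=1$ of
\be \label{ode}
f''+\frac{f'}{r}=\left[\frac{a^2}{r^2}-\frac{\sigma\lambda}{2}(1-f^2)\right]f,\qquad a''-\frac{a'}{r}=\sigma f^2a .
\ee
The parameter $\sigma>0$ will keep track of rescalings. A squeezed vortex of volume $V=\pi R^2$ obeys
\be \label{bc}
f(0)=0,\quad a(0)=N,\qquad f(R)=1,\quad a(R)=0,
\ee
and is continued by $f=1$, $a=0$ for $r>R$.

\subsection{The squeezed vortex}

For $0<R\le\infty$, let $\mathcal{C}_R$ consist of the bounded continuous pairs $(f,a)$, locally absolutely continuous for $r>0$, such that $f$ is non-decreasing, $0\le f\le1$, $a(0)=N$ and $\int_0^R(f'^2+B^2+U)\,r\,dr<\infty$. For finite $R$ we also require $f(R)=1$ and $a(R)=0$. With $x_+=\max(x,0)$ we define, for $p\ge0$,
\be
h(p,q)=pq+\frac12(p-q)_+^2 .
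\ee
It obeys $p^2/2\le h\le(p^2+q^2)/2$, with equality on the right exactly when $p\ge q$. The relaxed energy is
\be \label{J1}
J[f,a]=\pi Nf(0)^2+2\pi\int_0^R\left[h(f',q)+\frac12B^2+U(f)\right]r\,dr .
\ee
Integrating $ff'a$ by parts gives the Bogomolny form
\be \label{J2}
J[f,a]=\pi N+2\pi\int_0^R\left[\frac12u_+^2+\frac12B^2-\frac12(1-f^2)B+U(f)\right]r\,dr,\qquad u\equiv f'-q .
\ee
If $f(0)=0$, then $J\le E$, with equality when $u\ge0$.

As a function of $q$, $h$ is smallest at $q=0$ and is non-decreasing for $q\ge0$. Truncating $a$ to the interval $[0,N]$ therefore lowers $J$, unless $a$ already lies there.

For finite $R$, $J$ has a minimizer. Indeed, take a minimizing sequence with $0\le a\le N$. By (\ref{J1}), $f'$ and $B$ are bounded in $L^2(r\,dr)$. Along a subsequence they converge weakly, $a$ converges uniformly on $[0,R]$, and $f$ converges locally uniformly on $(0,R]$. The limit lies in $\mathcal{C}_R$, and (\ref{J2}) is lower semicontinuous because it is convex in $u$ and $B$.

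The following statement shows that the relaxation costs nothing at the minimum.

\medskip
\noindent {\bf Statement 1.} {\it Let $(f,a)$ minimize $J$ in $\mathcal{C}_R$. Assume either that $R$ is finite and (\ref{range}) holds, or that $R=\infty$, $\lambda<1$ and $f<1$ everywhere. Then $(f,a)$ solves (\ref{ode}), (\ref{bc}) with $\sigma=1$, and
\be \label{key}
f'>\frac{fa}{r}\ge0\qquad\mbox{for }0<r<R .
\ee
In particular, $J=E$. For finite $R$, $B$ is continuous and positive on $[0,R]$.}
\medskip

For the planar vortex with $\lambda<1$, the inequality (\ref{key}) is known from the stability analysis in \cite{GS}. Here we must derive it before we know that the field equations hold. We do so in four steps.

{\it Variation of $a$.} We know that $0\le a\le N$. Varying $a$ in (\ref{J2}) gives
\be \label{Bprime}
B'=fu_+-ff'=-f\min(f',q).
\ee
Hence $B$ is non-increasing and continuous up to the end points, with
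\be \label{Bosc}
B(0)-\frac12f^2\le B\le B(0),\qquad |B'|\le\frac ar .
\ee
For finite $R$, $a\ge0$ implies $B(R)\ge0$. If $B(R)$ vanished, Gronwall's inequality for $|a|+|B|$, started at $R$, would give $a\equiv0$. So $B\ge B(R)>0$. For $R=\infty$, $B$ is monotone and square integrable, so $B\ge0$ and $B\to0$. In both cases $\int_0^RB\,r\,dr\le N$.

{\it Positivity of $f$.} Suppose that $f$ vanishes exactly on $[0,r_0]$ with $r_0>0$. Let $r_\epsilon$ be the first radius where $f=\epsilon$, so that $r_\epsilon\to r_0$ as $\epsilon\to0$. The competitor $\max(f,\epsilon)$ has $u_+=0$ and a smaller $U$ on $(0,r_\epsilon)$. Minimality and (\ref{J2}) then give
\be
\int_{r_0}^{r_\epsilon}u_+^2\,r\,dr\le N\epsilon^2 .
\ee
On the other hand, $\int_{r_0}^{r_\epsilon}u_+dr\ge\epsilon-\epsilon N(r_\epsilon-r_0)/r_0\ge\epsilon/2$ for small $\epsilon$. By the Cauchy--Schwarz inequality the left-hand side is at least $r_0\epsilon^2/[4(r_\epsilon-r_0)]$, a contradiction. So $f>0$ for $r>0$.

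{\it Variation of $f$.} Put
\be
z=B-\frac\lambda2(1-f^2),\qquad M(r)=\int_0^r(u_+^2+f^2z)\,\rho\,d\rho .
\ee
For bounded $\xi$ with compact support in $(0,R)$, replace $f$ by $f\exp(-\epsilon\int_r^R\xi\,d\rho)$. This stays in $\mathcal{C}_R$ as long as $f'+\epsilon f\xi\ge0$. From (\ref{J2}),
\be
\left.\frac{dJ}{d\epsilon}\right|_{\epsilon=0}=2\pi\int_0^R\xi\,(rfu_+-M)\,dr .
\ee
Every $\xi\ge0$ is allowed for $\epsilon>0$, so $rfu_+\ge M$ almost everywhere. Both signs of $\epsilon$ are allowed if $\xi$ vanishes outside a set $\{f'\ge\delta\}$ with $\delta>0$. So equality holds where $f'>0$, and in particular where $u_+>0$. Together these facts say that
\be
rfu_+=M_+ .
\ee
With (\ref{Bprime}) we arrive at
\be \label{Mz}
M'=\frac{M_+^2}{rf^2}+rf^2z,\qquad z'=\frac{M_+}{r}-(1-\lambda)ff' .
\ee
The first equation shows that $M$ is continuously differentiable on $(0,R)$.

{\it Positivity of $M$.} Let first $\lambda>1$ and $\lambda V\le4\pi N$. The maximum $B(0)$ is at least the mean value $2\pi N/V\ge\lambda/2$. Then (\ref{Bosc}) gives $z\ge(\lambda-1)f^2/2>0$, and so $M>0$.

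Let now $\lambda\le1$. We claim that $z>0$ at every $r_1\in(0,R)$ where $M\le0$. Otherwise $Y=M_++z_+$ vanishes at $r_1$. By (\ref{Mz}), $Y'\le CY$ on compact intervals to the right of $r_1$, so $Y=0$ for all $r\ge r_1$. For finite $R$ this contradicts $z(R)=B(R)>0$. For $R=\infty$, it makes $z$ non-positive and non-increasing beyond $r_1$, with limit zero. Then $z$ vanishes there, and $f$ is constant there because $\lambda<1$. This contradicts $f<1$ and $f\to1$, and the claim follows.

Thus $M'>0$ wherever $M\le0$. If $M(r_1)\le0$ for some $r_1>0$, then, as $M(0)=0$, the minimum of $M$ on $[0,r_1]$ would be attained at some point of $(0,r_1]$. At that point $M'>0$, which is impossible. So again $M>0$.

We have shown that $u=M/(rf)>0$, which is (\ref{key}). Eq.~(\ref{Bprime}) becomes the second equation in (\ref{ode}), and $(rfu)'=r(u^2+f^2z)$ becomes the first. From $(\ln f)'>a/r$ and $a(0)=N$ we get $f(0)=0$. If $R=\infty$, then $a$ is monotone and $\int q^2r\,dr\le\int f'^2r\,dr<\infty$, so $a\to0$. This proves Statement 1.

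\subsection{Comparison of squeezed vortices}

By a profile we mean a solution of (\ref{ode}), (\ref{bc}) with finite $R$, such that $f'>0$ on $(0,R)$ and $-a'/r$ is continuous and positive on $[0,R]$.

\medskip
\noindent {\bf Statement 2.} {\it If two profiles have $\sigma_1\ge\sigma_2$ and $R_1\le R_2$, then $f_1\ge f_2$ and $a_1\le a_2$ on $[0,R_1]$.}
\medskip

We use the sliding method \cite{BN}, with dilations in place of translations. Write $f=r^NF$ and $a=N-r^2G$, and let $\Delta_n$ be the radial Laplacian in $n$ dimensions. Then
\be \label{FG}
\Delta_{2N+2}F=\left[\frac{a^2-N^2}{r^2}-\frac{\sigma\lambda}{2}(1-f^2)\right]F,\qquad \Delta_4G=-\sigma\frac{f^2a}{r^2}.
\ee
The function $G$, and hence the bracket, is continuous at $r=0$. Regarded as a linear equation, the first equation has a regular solution which does not vanish at the origin, and a singular one of order $r^{-2N}$. The latter is excluded because $f$ is bounded. Consequently $F$, and then also $G$, is a positive $C^2$ radial function on the closed ball of radius $R$.

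For $s>1$, the pair $(\tilde f,\tilde a)(r)=(f_1,a_1)(sr)$ is a profile with parameter $s^2\sigma_1>\sigma_2$ and radius $R_1/s<R_2$. It has $\tilde F(r)=s^NF_1(sr)$ and $\tilde G(r)=s^2G_1(sr)$. Let $S$ be the set of $s>1$ for which $\tilde F\ge F_2$ and $\tilde G\ge G_2$ on $[0,R_1/s]$. This set is closed in $(1,\infty)$ and contains all large $s$. For $s\in S$ we have $f_2\le\tilde f\le1$ and $0\le\tilde a\le a_2$, so (\ref{FG}) gives
\be
\Delta_{2N+2}(\tilde F-F_2)\le C(\tilde F-F_2),\qquad \Delta_4(\tilde G-G_2)\le C(\tilde G-G_2)
\ee
for some constant $C\ge0$. Both differences are positive at $r=R_1/s$, where $\tilde f=1>f_2$ and $\tilde a=0<a_2$. By the strong maximum principle they are positive on all of $[0,R_1/s]$. So $S$ is also open, and $S=(1,\infty)$. The limit $s\to1$ proves Statement 2.

\subsection{Vortex size and non-zero pressure}

Assume (\ref{range}). By Statements 1 and 2 there is exactly one profile $(f_R,a_R)$ with $\sigma=1$ and radius $R$. From now on this is what we call the squeezed vortex. Its energy is
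\be
E(V)=\min_{\mathcal{C}_R}J ,
\ee
which is non-increasing in $V$, as one sees by continuing a pair with the vacuum.

The radial stress is $T_{rr}=\frac12(f'^2-q^2+B^2)-U$, and (\ref{ode}) implies the standard identity $(r^2T_{rr})'=2r\mathcal{P}$. The average pressure therefore equals the stress on the boundary,
\be \label{P}
P(V)\equiv\frac1V\int d^2x\,\mathcal{P}=\frac12\left[f_R'(R)^2+B_R(R)^2\right]>0 .
\ee
The pair $(f_R,a_R)(Rx)$ is a profile of radius one with $\sigma=R^2$. By Statement 2, $f_R(Rx)$ increases and $a_R(Rx)$ decreases with $R$. Their values at $x=1$ are fixed, so the slopes $Rf_R'(R)$ and $R^2B_R(R)$ are non-increasing in $R$. Since $B_R(R)>0$, it follows that
\be \label{PV}
PV=\frac\pi2\left[\big(Rf_R'(R)\big)^2+\frac{\big(R^2B_R(R)\big)^2}{R^2}\right]\quad\mbox{is strictly decreasing in }V .
\ee
In particular, $P$ is strictly decreasing.

Next we prove (\ref{thermo}). Let $E_B$, $E_D$ and $E_U$ be the magnetic, gradient and potential energies at volume $V_0$, so that $P(V_0)V_0=E_B-E_U$. Dilating this vortex to the volume $V=V_0+\delta$ and using $J\le E$ gives
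\be \label{dil}
E(V)\le\frac{V_0}{V}E_B+E_D+\frac{V}{V_0}E_U=E(V_0)-P(V_0)\,\delta+\frac{E_B\,\delta^2}{VV_0}.
\ee
The same inequality holds with $V$ and $V_0$ exchanged. Adding the two, we find for $\delta>0$
\be
0<P(V_0)-P(V)\le\frac{2E(V_0)}{VV_0}\,\delta .
\ee
So $P$ is locally Lipschitz continuous. The two inequalities now enclose the difference quotient of $E$ between $-P(V_0)+O(\delta)$ and $-P(V)+O(\delta)$. Hence $dE/dV=-P$ at every volume in the range (\ref{range}), and $E$ is strictly convex there.

Finally, $B$ has the mean value $2\pi N/V$ and, by (\ref{Bosc}), takes its values in an interval of length $1/2$. Its variance is thus at most $1/16$. With $0\le U\le\lambda/8$, the definition of $P$ gives
\be \label{high}
-\frac\lambda8\le P-\frac{2\pi^2N^2}{V^2}\le\frac1{32},
\ee
which fixes the equation of state at high pressure.

\subsection{The limit of small pressure}

Let $\lambda\le1$ and $R\ge1$, and put $m=\sqrt\lambda$, $\eta=1-f_R$ and $y=a_R/r$. The field equations read
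\be \label{tails}
\Delta_2y=\left(f_R^2+\frac1{r^2}\right)y,\qquad -\Delta_2\eta+\frac\lambda2f_R(1+f_R)\,\eta=y^2f_R .
\ee
We multiply the second equation by $rI_0(mr)$ and the first by $rI_1(r)$, where $I_\nu$ and $K_\nu$ denote the modified Bessel functions. Integration by parts gives the exact relations
\begin{align}
Rf_R'(R)\,I_0(mR)&=\int_0^R\left[\frac\lambda2(3\eta^2-\eta^3)+y^2f_R\right]I_0(mr)\,r\,dr, \label{cH}\\
RB_R(R)\,I_1(R)&=N+\int_0^R(1-f_R^2)\,a_R\,I_1(r)\,dr . \label{cA}
\end{align}

To pass to the limit we need bounds which are uniform in $R$. Since $f_R$ increases with $r$, we have $\pi r^2U(f_R(r))\le E(\pi R^2)\le E(\pi)$. So $f_R\ge1-m/8$ beyond a radius independent of $R$. There we apply the maximum principle to (\ref{tails}), using $\Delta_2e^{-\mu r}\le\mu^2e^{-\mu r}$, and obtain in turn
\be
y\le Ce^{-(1-m/8)r},\qquad \eta\le Ce^{-3mr/4}.
\ee
By Statement 2, at fixed $r$ the function $f_R$ decreases and $a_R$ increases with $R$. In particular, $f_R\le f_1=O(r^N)$ and $a_1\le a_R\le N$ near the origin. The limit $(f_\infty,a_\infty)$ therefore solves (\ref{ode}), (\ref{bc}) with $R=\infty$. This problem has exactly one solution for every $N\ge1$ and $\lambda>0$ (Theorem A of \cite{Mu1}), which we call the planar $N$-vortex. By Fatou's lemma its energy is at most
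\be
E_\infty\equiv\lim_{V\to\infty}E(V).
\ee

By dominated convergence, the right-hand sides of (\ref{cH}) and (\ref{cA}) tend to the same expressions evaluated on the planar vortex. We call these positive limits $c_H$ and $c_A$. Variation of constants in (\ref{tails}) identifies them with the usual tail amplitudes, $1-f_\infty\sim c_HK_0(mr)$ and $B_\infty\sim c_AK_0(r)$. Inserting $I_\nu(x)\sim e^x/\sqrt{2\pi x}$ into (\ref{P}) and integrating (\ref{thermo}), we find as $R=\sqrt{V/\pi}\to\infty$
\be \label{low}
P\sim\frac\pi R\left(mc_H^2e^{-2mR}+c_A^2e^{-2R}\right),\qquad
E(V)-E_\infty\sim\pi^2\left(c_H^2e^{-2mR}+c_A^2e^{-2R}\right).
\ee
Here $\sim$ means that the ratio of the two sides tends to one.

\section{General case}

We now drop every assumption on symmetry. A configuration is any pair $(\phi,A)$ in $H^1_{\rm loc}(\mathbb{R}^2)$ with finite energy. As in \cite{ASW}, its geometric volume is the measure of the set $\{\mathcal{E}>0\}$. This set need not be regular, bounded or connected. With
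\be
j={\rm Im}\,(\bar\phi D\phi),\qquad \omega={\rm Im}\,(\overline{D_1\phi}D_2\phi),
\ee
one has $\curl j=2\omega-|\phi|^2B$ in the sense of distributions. The topological charge density
\be
\rho_q=\frac1{2\pi}(B+\curl j)=\frac1{2\pi}\left[(1-|\phi|^2)B+2\omega\right]
\ee
is integrable, and its integral is the vortex number $N$ (see, e.g., \cite{CJ,Mu2}). Our main result is the following.

\medskip
\noindent {\bf Statement 3.} {\it Let $N\ge1$.

(a) Let $V$ be finite and let (\ref{range}) hold. Every configuration with vortex number $N$ and geometric volume at most $V$ has energy $E\ge E(V)$. Equality holds only for the squeezed vortex of volume $V$, up to translations and gauge transformations.

(b) Let $\lambda\le1$. Every configuration with vortex number $N$ has $E\ge E_\infty$, and the planar $N$-vortex attains this bound. For $\lambda<1$ it is the only configuration which does, up to translations and gauge transformations.}
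\medskip

By part (a), $E(V)$ is the true ground state energy. Hence (\ref{thermo}), (\ref{PV}), (\ref{high}) and (\ref{low}) describe the full theory.

{\it Preliminaries.} We shall use repeatedly that $\int d^2x\,\curl X=0$ if both $X$ and $\curl X$ are integrable. This follows by testing with a cutoff function of large radius.

Replacing $\phi$ by $\phi/\max(1,|\phi|)$ does not increase the volume, and it lowers the energy unless $|\phi|\le1$ already. It changes $j$ by at most $(|\phi|^2-1)_+|D\phi|$, which is integrable, so $N$ is preserved. We may therefore assume $g\equiv|\phi|\le1$. If the volume is finite, then $j$ and $B$ are integrable, and $\int d^2x\,B=2\pi N$.

Put $v=j/g^2$ where $g>0$ and $v=0$ elsewhere, and let $\nabla^\perp=(-\partial_2,\partial_1)$. Almost everywhere, $|D\phi|^2=|\nabla g|^2+g^2|v|^2$ and $\omega=g\,v\cdot\nabla^\perp g$. For any Borel function $\kappa:[0,1]\to[0,1]$ we may thus complete a square,
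\be \label{square}
|D\phi|^2=\left(1-\kappa(g)^2\right)|\nabla g|^2+2\kappa(g)\,\omega+\left|gv-\kappa(g)\nabla^\perp g\right|^2 .
\ee
The choice $\kappa=1$ is that of Bogomolny \cite{Bo}. We shall adapt $\kappa$ to the configuration instead.

The middle term is controlled by the identity
\be \label{top}
\int d^2x\,\left[\kappa(g)\,\omega+W(g)B\right]=2\pi NW(0),\qquad W(t)\equiv\int_t^1\kappa(\tau)\,\tau\,d\tau .
\ee
To prove it, suppose first that $\kappa$ vanishes near zero. Then $\gamma(t)=(W(0)-W(t))/t^2$ is Lipschitz, with $t\gamma'+2\gamma=\kappa$ and $\gamma(1)=W(0)$. The field $X=(\gamma(g)-\gamma(1))\,j$ is integrable, because $|X|\le C(1-g)|D\phi|$. Its curl,
\be
\curl X=\kappa(g)\,\omega+W(g)B-2\pi W(0)\rho_q ,
\ee
is integrable too, because $0\le W(g)\le(1-g^2)/2$. This gives (\ref{top}), and general $\kappa$ follows by dominated convergence.

One consequence is that $t_0={\rm ess\,inf}\,g$ vanishes. Otherwise the indicator function of $(0,t_0)$ would make the left-hand side of (\ref{top}) zero and the right-hand side positive.

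{\it Rearrangement.} The function $\psi=1-g$ is non-negative and belongs to $H^1(\mathbb{R}^2)$. Let $\psi^*$ be its symmetric decreasing rearrangement. We need two known facts \cite{BZ,BF}. The first is the P\'olya--Szeg\H{o} inequality $\int|\nabla\psi|^2\ge\int|\nabla\psi^*|^2$. The second is the Brothers--Ziemer theorem: if equality holds, and $\nabla\psi^*\ne0$ almost everywhere on $\{0<\psi^*<\sup\psi^*\}$, then $\psi$ is a translate of $\psi^*$.

Put $f=1-\psi^*$. This is a non-decreasing function of $r$ with $f(0)=0$, and it has the same potential energy as $g$. Moreover,
\be \label{PS}
\int d^2x\,k(g)|\nabla g|^2\ge\int d^2x\,k(f)f'^2\qquad\mbox{for every Borel function }k\ge0 .
\ee
For the indicator function of an interval, this is the P\'olya--Szeg\H{o} inequality for a truncation $\min((\psi-t_1)_+,t_2-t_1)$. Both sides are integrals of $k$ against finite measures on $[0,1]$, so the general case follows.

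Next we rearrange the flux. In case (a), choose a set $\Omega\supset\{\mathcal{E}>0\}$ of measure $V=\pi R^2$. In case (b), take $\Omega=\{g<1\}$ and $R=\infty$. Let $\mathbb{D}$ be the centred disc with the measure of $\Omega$, possibly the whole plane. Then $g$ on $\Omega$ and $f$ on $\mathbb{D}$ have the same distribution.

Let $\bar B(g)$ be the conditional expectation of $B$ given $g$, with respect to area on $\Omega$. It is well defined also in case (b), because $\{g\le t\}$ has finite area for $t<1$. Define $B^*=\bar B(f)$ on $\mathbb{D}$ and $B^*=0$ outside. By construction and by Jensen's inequality,
\be \label{flux}
\int d^2x\,W(f)B^*=\int d^2x\,W(g)B,\qquad \int d^2x\,B^{*2}\le\int d^2x\,B^2 .
\ee
Finally, put $a(r)=N-\int_0^rB^*\rho\,d\rho$ and $q=fa/r$. In case (a) the total flux is preserved, so $a(R)=0$.

We now choose $\kappa$. A radius with $f'(r)>0$ is the only radius at which $f$ takes the value $f(r)$. At all such values we may therefore set
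\be \label{kappa}
\kappa(f(r))=\min\left(1,\frac{q_+(r)}{f'(r)}\right),
\ee
and we put $\kappa=0$ at all other values. Checking the cases $q\le0$, $0<q<f'$ and $q\ge f'$ shows that, almost everywhere,
\be \label{opt}
\frac12\left(1-\kappa(f)^2\right)f'^2+\kappa(f)f'q=h(f',q_+).
\ee
Further, (\ref{top}), (\ref{flux}) and an integration by parts give
\be \label{cross}
\int d^2x\,\kappa(g)\,\omega=2\pi NW(0)-\int d^2x\,W(f)B^*=2\pi\int_0^R\kappa(f)f'q\,r\,dr .
\ee
For $R=\infty$ the boundary term vanishes because $a=O(r)$ by the Cauchy--Schwarz inequality, while the monotone and square integrable function $1-f^2$ is $o(1/r)$.

Let $\hat a$ be the truncation of $a$ to $[0,N]$, so that $(f,\hat a)\in\mathcal{C}_R$. We insert (\ref{square}) into the energy and use (\ref{PS}) with $k=1-\kappa^2$, followed by (\ref{flux}), (\ref{cross}) and (\ref{opt}). The result is
\be \label{main}
E[\phi,A]\ge J[f,\hat a]+\frac12\int d^2x\left|gv-\kappa(g)\nabla^\perp g\right|^2 .
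\ee

{\it Finite volume.} Since $J\ge E(V)$ on $\mathcal{C}_R$, the bound in (a) follows. Suppose that it is attained. Then every inequality leading to (\ref{main}) is an equality, and $(f,\hat a)$ is the squeezed vortex. Also $a=\hat a$, because otherwise the truncation would have lowered the magnetic energy.

By (\ref{key}), $\kappa(f)=q/f'<1$ at all levels in $(0,1)$. The two measures in (\ref{PS}) are ordered, carry no mass at the end points, and give the same integral to the positive function $1-\kappa^2$. They must then coincide, so equality holds in the P\'olya--Szeg\H{o} inequality. As $f'>0$ on $(0,R)$, the Brothers--Ziemer theorem gives $g=f(r)$ after a translation.

The square in (\ref{main}) vanishes, so $v=(a/r)\,e_\theta$ for $r<R$. This disc uses up the whole volume, so $g=1$ and $v=0$ outside it. Thus $g$ and $v$ are those of the squeezed vortex $(\phi_0,A_0)$. Away from the origin, $\chi=\phi/\phi_0$ has modulus one and $A-A_0=-i\bar\chi\nabla\chi$. Hence $A-A_0\in H^1_{\rm loc}$ has zero curl and equals a gradient $\nabla\alpha$, and $\chi$ is a constant multiple of $e^{i\alpha}$. This proves (a).

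{\it Infinite volume.} We first show that $J\ge E_\infty$ on $\mathcal{C}_\infty$. Take a pair with $0\le a\le N$ and a large $L$. Multiply $a$ by a cutoff which falls linearly from one to zero on $[L,2L]$. Replace $f$ on $[2L,2L+1]$ by the linear function which joins $f(2L)$ to one. The first change does not increase $h$, and it increases the $L^2$ norm of $B$ by at most $O(1/L)$. The second costs $O(L(1-f(2L))^2)$, which tends to zero. The new pair lies in $\mathcal{C}_{2L+1}$, where $J\ge E_\infty$, and the claim follows as $L\to\infty$.

By (\ref{main}), every configuration has $E\ge E_\infty$. We saw that the planar vortex has energy at most $E_\infty$, so it attains the bound.

Let now $\lambda<1$, and let $(\phi,A)$ be any configuration which attains the bound. It solves the field equations and is smooth in a suitable gauge \cite{JT}. The function $w=1-g^2\ge0$ obeys $-\Delta w+\lambda g^2w=2|D\phi|^2$ and is not identically zero. By the strong maximum principle $g<1$ everywhere, and so $f<1$ everywhere. By (\ref{main}), $(f,\hat a)$ minimizes $J$ in $\mathcal{C}_\infty$. Statement 1 shows that it solves (\ref{ode}), (\ref{bc}) and obeys (\ref{key}), so it is the planar vortex. The equality argument given for finite volume now applies with $R=\infty$, and (b) is proved.

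\section{Discussion}

Consider first the critical coupling $\lambda=1$. At zero pressure, any $N$ points in the plane are the zeros of a solution with energy $\pi N$ \cite{Ta}. This is a degenerate family of the kind whose response to pressure was left open in \cite{AHW}. Statement 3 shows that at any finite volume only the translations survive as a degeneracy of the ground state, and that all $N$ zeros coincide. Here $E_\infty=\pi N$, and the Bogomolny equation $B=(1-f^2)/2$ gives $c_A=c_H\equiv c_N$. The Bogomolny bound is therefore replaced by the sharp bound
\be
E\ge E(V)=\pi N+2\pi^2c_N^2\,e^{-2\sqrt{V/\pi}}\,(1+o(1)),\qquad V\to\infty .
\ee
Two squeezed vortices on disjoint discs form an admissible configuration which is not round. Displaying the vortex number as an index, we conclude for all $\lambda\le1$ that
\be
E_{N_1+N_2}(V_1+V_2)<E_{N_1}(V_1)+E_{N_2}(V_2).
\ee
So pressure binds even critical vortices, which exert no static forces on each other when free.

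Next, for $\lambda\le1$ the function $P(V)$ decreases continuously from infinity to zero. By Statement 3 and strict convexity, the energy plus $P$ times the geometric volume has exactly one global minimum for each $P>0$, up to symmetries. Apart from a constant, this is the extended functional of \cite{AHW,ASW}. There is thus no first-order transition at any pressure. The infinite compressibility at $P=0$ noted in \cite{AHW} takes, by (\ref{low}), the precise form
\be
V\sim\frac{\pi}{4\lambda}\ln^2\frac1P,\qquad P\to0,
\ee
with a coefficient independent of $N$.

Vortices which fill a closed surface behave differently. At $\lambda=1$ they have $P=2\pi^2N^2/V^2-1/8$ below the Bradlow area $4\pi N$, and $P=0$ above it \cite{ASW}. In the plane the first expression is the lower bound in (\ref{high}), and the pressure never vanishes at finite volume.

Finally, some restriction like (\ref{range}) is necessary. For $\lambda>1$ and $N\ge2$, the planar vortex has the least energy among round configurations \cite{BC,Mu1}, but it has a negative mode \cite{GS}. A compactly supported perturbation along this mode, followed by a cutoff of the tail far away, gives a configuration of finite volume with less energy than any round one. So the ground state is round for $V\le4\pi N/\lambda$, whereas no round configuration is a ground state for large $V$. We have not determined where this change occurs. The case $N=1$, $\lambda>1$ at finite $V>4\pi/\lambda$ also remains open.

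\section{Conclusions}

For abelian Higgs vortices in the range (\ref{range}), we have shown that the equality of the geometric and the thermodynamical volume holds for the ground state, with no assumption on its existence, shape or regularity. The ground state is unique and round. Its pressure is at once the average of the pressure density, the stress on its boundary and the derivative $-dE/dV$, and it obeys (\ref{PV}), (\ref{high}) and, for $\lambda\le1$, (\ref{low}). At infinite volume the same argument shows that the round type I vortex is the unique global minimum for every vortex number.

The proof uses the fact that in the plane the circulation around a level set of the Higgs modulus is fixed by the winding and the flux which it encloses. An extension to monopoles or to skyrmions in three dimensions would need a substitute for this relation.

\end{document}
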